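\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbe}{\mathbb{E}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\qtr}{\mathbb{Q}^{\mathrm{tr}}}
\newcommand{\KL}{\operatorname{D}}
\newcommand{\abs}[1]{\lvert #1\rvert}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title[Sum-product estimates for weighted products]{Near-quadratic sum-product estimates for weighted products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\epsilon>0$. We prove that, for all but finitely many pairs of coprime non-zero integers $m,n$, every finite set $A$ of non-zero integers satisfies
\[\max\big(\abs{A+A},\abs{\{a^mb^n: a,b\in A\}}\big)\gg_\epsilon \abs{A}^{2-\epsilon}.\]
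We also prove that, for every such $A$, the ordinary sum-product inequality holds with exponent $2-\epsilon$ for all but $O_\epsilon(1)$ of the sets $\{a^j:a\in A\}$. Nothing is assumed about the size or the prime factors of the elements. Both results remain true for totally real algebraic numbers of arbitrary degree, where the sum-product conjecture itself is false.
\end{abstract}

\maketitle

Erd\H{o}s and Szemer\'edi \cite{Er77,ErSz83} conjectured that every finite $A\subset\bbz$ has
\begin{equation}\label{eq-conj}
\max(\abs{A+A},\abs{AA})\gg_\epsilon\abs{A}^{2-\epsilon}
\end{equation}
for all $\epsilon>0$. Bloom, Sawin, Schildkraut, and Zhelezov \cite{BSSZ26} recently showed that \eqref{eq-conj} fails over $\bbr$, using algebraic integers in totally real fields of large degree. The lower bounds in the literature for arbitrary sets remain close to Solymosi's exponent $4/3$ \cite{So09}; Jia and Shen \cite{JiSh26} place the true exponent over $\bbr$ between $1.3387$ and $1.8978$.

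Much more can be said when the elements of $A$ have few prime factors. For such sets Hanson, Rudnev, Shkredov, and Zhelezov \cite{HRSZ25} obtained the exponent $5/3$, and Agrawal, Bloom, and Petridis \cite{ABP25}, whose paper was our starting point, obtained $12/7$. The conjectured exponent has since been reached.

\begin{theorem}[Zhang, Zeng, and Wang \cite{ZZW26}]\label{th-old}
If each element of a finite set $A\subset\bbz\backslash\{0\}$ has $o(\log\abs{A}/\log\log\abs{A})$ distinct prime factors, then
\[\max(\abs{A+A},\abs{AA})\geq\abs{A}^{2-o(1)}.\]
\end{theorem}

All three papers use the hypothesis to produce a multiplicative group of rank $o(\log\abs{A})$, and a general set provides no such group. Here we obtain the exponent $2-\epsilon$ with no hypothesis on the set, at the price of weighting the two factors in the product. Write $A^{[j]}=\{a^j:a\in A\}$, and let $\qtr\supset\bbq$ be the field of all totally real algebraic numbers.

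\begin{theorem}\label{th-main}
For every $\epsilon>0$ there is $d_0$ such that the following holds. If $m,n$ are coprime non-zero integers with $\max(\abs m,\abs n)\geq d_0$, and $A,B\subset\qtr\backslash\{0\}$ have $N$ elements each, then
\[\max\big(\abs{A+B},\abs{A^{[m]}B^{[n]}}\big)\gg_\epsilon N^{2-\epsilon}.\]
\end{theorem}

For example, there is an absolute constant $d$ such that any $N$ integers determine $\gg N^{1.99}$ values of $a+b$ or $\gg N^{1.99}$ values of $ab^d$. The incidence method of Elekes \cite{El97,ENR00} gives the exponent $5/4$ for every $m$ and $n$, and we know of no earlier bound that improves as the weights grow.

Theorem~\ref{th-main} does not prove \eqref{eq-conj}, which is the case $m=n=1$. No argument valid in $\qtr$ could do so, since the sets of \cite{BSSZ26} lie in that field. Their construction also shows that the $\epsilon$ cannot be removed for any fixed $m$ and $n$: the exponent over $\qtr$ is at most $2-c/\max(\abs m,\abs n)$ (Proposition~\ref{prop-sharp}). Thus the exponent tends to $2$ without ever attaining it. Our $d_0$ is effective but extremely large.

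The method does say something about ordinary sums and products. Even when \eqref{eq-conj} fails for a set, it holds for almost all of its powers.

\begin{theorem}\label{th-main2}
Let $\epsilon>0$ and let $A\subset\qtr\backslash\{0\}$ be finite. For all but $O_\epsilon(1)$ positive integers $j$,
\[\max\big(\abs{A^{[j]}+A^{[j]}},\abs{A^{[j]}A^{[j]}}\big)\gg_\epsilon\abs{A}^{2-\epsilon}.\]
Moreover, if $d$ is sufficiently large in terms of $\epsilon$ alone, then
\[\max\big(\abs{A+A^{[d]}},\abs{AA}\big)\gg_\epsilon\abs{A}^{2-\epsilon}.\]
\end{theorem}

Our last result concerns the $k$-fold sumset $kA$. Work of Chang \cite{Ch03}, Bourgain and Chang \cite{BoCh04}, and P\'alv\"olgyi and Zhelezov \cite{PaZh21} shows that, for integers, $kA$ is nearly as large as possible when $AA$ is nearly as small as possible. For weighted products any power saving is enough.

\begin{theorem}\label{th-main3}
Let $\epsilon>0$ and $k\geq2$. If $m,n$ are coprime non-zero integers with $\max(\abs m,\abs n)$ sufficiently large in terms of $\epsilon$ and $k$, then every finite $A\subset\qtr\backslash\{0\}$ satisfies
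\[\abs{A^{[m]}A^{[n]}}\gg_{\epsilon,k}\abs{A}^{2-\epsilon}\quad\text{or}\quad\abs{kA}\gg_{\epsilon,k}\abs{A}^{k-\epsilon}.\]
\end{theorem}

All three follow from one asymmetric statement, Theorem~\ref{th-precise}. Its proof uses neither $S$-unit equations nor any form of Freiman's theorem. The only arithmetic inputs are the product formula and Schinzel's lower bound for heights.

Section~\ref{sec-defs} fixes notation and Section~\ref{sec-sketch} outlines the argument. Sections~\ref{sec-mult} and \ref{sec-ext} turn a counterexample into a well-behaved configuration of points and lines, and Section~\ref{sec-local} studies its slopes at a single place. The theorems are proved in Sections~\ref{sec-sum} and \ref{sec-pow}, and Section~\ref{sec-sharp} contains the construction.

\section{Definitions}\label{sec-defs}

Throughout, $K$ is a totally real number field, and no constant depends on $K$. The only roots of unity in $K$ are $\pm1$, so $\abs{A^{[j]}}\geq\abs{A}/2$ for $A\subset K^\times$ and $j\neq0$.

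For a place $v$ of $K$, let $\abs{\cdot}_v$ extend the usual real or $p$-adic absolute value on $\bbq$, and put $n_v=[K_v:\bbq_v]/[K:\bbq]$. The weights of the places above any one place of $\bbq$ sum to $1$. By the product formula, the Weil height of $x\in K^\times$ is
\[h(x)=\sum_vn_v\log^+\abs{x}_v=\frac12\sum_vn_v\big\lvert\log\abs{x}_v\big\rvert,\]
and if $x\neq1$ then
\begin{equation}\label{eq-liouville}
\sum_vn_v\log^+\frac{1}{\abs{x-1}_v}=h(x-1)\leq h(x)+\log2.
\end{equation}
Schinzel \cite{Sc73} proved that every totally real $x\neq0,\pm1$ has
\begin{equation}\label{eq-schinzel}
h(x)\geq\tfrac12\log\tfrac{1+\sqrt5}{2}>0.24.
\end{equation}

All random variables take finitely many values. We write $H$, $I$, and $\KL(\cdot\,\|\,\cdot)$ for entropy, mutual information, and relative entropy, with natural logarithms. The Kaimanovich--Vershik inequality \cite{KaVe83} states that independent $U,V,W$ in an abelian group satisfy
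\begin{equation}\label{eq-kv}
H(U+V+W)-H(U+V)\leq H(V+W)-H(V).
\end{equation}
If $z,u$ are independent in $K^\times$, and $\pi_x$ denotes the law of $xu$, then
\begin{equation}\label{eq-var}
I(z;zu)=H(zu)-H(u)=\min_\mu\bbe\KL(\pi_z\,\|\,\mu),
\end{equation}
where the minimum is over distributions $\mu$ on $K^\times$ and is attained at the law of $zu$.

\section{Sketch of the proofs}\label{sec-sketch}

Take $(m,n)=(1,d)$, and suppose that both $A+B$ and $AB^{[d]}$ have at most $N^{2-\epsilon}$ elements. Then a typical pair $(x,y)\in A\times B$ can be moved to $(x\gamma^d,y\gamma^{-1})\in A\times B$ for polynomially many $\gamma$. We reach a contradiction in four steps.

\begin{enumerate}
\item We build a random multiplier $z$ whose law is almost unchanged, in the sense of entropy, by these $\gamma$.
\item As in \cite{El97}, we read $x+w=z^{-d}(xz^d)+w$ as an incidence between the point $(xz^d,w)$ and a line whose slope is determined by $z^d$. Doing the same for $y$ gives a second incidence, with slope determined by $z$. We treat the two together, and pass to the distribution on incidences that maximises an entropy functional. There no small set of incidences is nearly closed, and every valuation of $z$ has light tails.
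\item Fix a place $v$, and let $\sigma_v$ be the spread of $\log\abs{z}_v$. Many points lie on both steep and shallow lines. Shallow lines transfer concentration from the first coordinate to the second, and steep lines transfer it back at a finer scale. Hence a positive proportion of the points lie in a very small box, and this forces a positive proportion of the slopes to be very close together. The first incidence gives $\abs{(z/z')^d-1}_v\leq e^{-cd\sigma_v}$ for a positive proportion of independent pairs $z,z'$. The second shows that at finite places this happens because $z/z'$ is close to $1$, and not to some other $d$th root of unity.
\item We sum over $v$, as in Gallagher's larger sieve \cite{Ga71}. Roughly speaking, $z/z'-1$ turns out to have about $d$ times the height of $z/z'$, contradicting \eqref{eq-liouville}.
\end{enumerate}

Only the last step needs $d$ to be large. The first step replaces a structure theorem for sets with a small power saving in their sumset, of the kind proved in $\mathbb{F}_2^n$ by Cohen and Zakharov \cite{CoZa25}. Using valuations to separate sums goes back to Chang \cite{Ch03}, and an entropic version of that idea underlies \cite{ZZW26}. That argument needs valuations which are widely dispersed, whereas ours applies even if each valuation takes only two values.

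\section{Finding an almost invariant multiplier}\label{sec-mult}

We first show that the information lost in forming $X+Y$ grows sublinearly when independent copies are added.

\begin{lemma}\label{lem-sublinear}
Let $X_1,X_2,\ldots$ be copies of $X$ and $Y_1,Y_2,\ldots$ copies of $Y$, all independent, in an abelian group. Suppose that $H(X),H(Y)\leq L$. For every integer $M\geq2$ there is $1\leq k\leq M^M$ with
\[H(X_1+\cdots+X_k\mid X_1+Y_1,\ldots,X_k+Y_k)\leq2kL/M.\]
\end{lemma}
\begin{proof}
Let $S_k=X_1+\cdots+X_k$ and $R_k=Y_1+\cdots+Y_k$. By \eqref{eq-kv}, the function $j\mapsto H(S_j+R_k)-H(R_k)$ is concave, and it vanishes at $0$. Therefore
\[\frac{H(S_k+R_k)-H(R_k)}{k}\geq\frac{H(S_{Mk}+R_k)-H(R_k)}{Mk}\geq\frac{H(S_{Mk})}{Mk}-\frac LM.\]
The entropy in the statement is at most $H(S_k\mid S_k+R_k)$, and
\[\frac{H(S_k\mid S_k+R_k)}{k}=\frac{H(S_k)+H(R_k)-H(S_k+R_k)}{k}\leq\frac{H(S_k)}{k}-\frac{H(S_{Mk})}{Mk}+\frac LM.\]
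The right-hand side, summed over $k=1,M,\ldots,M^{M-1}$, is at most $2L$.
\end{proof}

Let $m,n$ be coprime and non-zero, and fix integers $i,j$ with $im+jn=1$. Let $X$ and $Y$ be independent and uniform on non-empty sets $A,B\subset K^\times$. Put $T=X^mY^n$ and $\Gamma=X^jY^{-i}$, so that
\begin{equation}\label{eq-coords}
X=T^i\Gamma^n\quad\text{and}\quad Y=T^j\Gamma^{-m}.
\end{equation}

\begin{proposition}\label{prop-mult}
For every $\delta>0$ there is $k_0$ such that the following holds when $N$ is large in terms of $\delta$ and $\abs A,\abs B\leq N$. There are random variables $z,u$ in $K^\times$, independent of each other and of $(X,Y)$, each taking at most $N^{k_0}$ values, such that
\[H(\Gamma z\mid T)-H(z)\leq\delta\log N\quad\text{and}\quad I(z;zu)\leq\delta\log N.\]
\end{proposition}
\begin{proof}
Take independent copies $(T_l,\Gamma_l)$ of $(T,\Gamma)$, and put
\[F(k)=H(\Gamma_1\cdots\Gamma_k\mid T_1,\ldots,T_k).\]
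The $\Gamma_l$ remain independent after conditioning on the $T_l$, so $F$ is concave by \eqref{eq-kv}. Given the $T_l$, the product $X_1^m\cdots X_k^m$ determines $\Gamma_1\cdots\Gamma_k$ up to sign. Lemma~\ref{lem-sublinear}, applied to $X^m$ and $Y^n$ in $K^\times$, thus gives $F(k)\leq(2k/M)\log N+\log2$ for some $k\leq M^M$. By concavity, for every $\delta'>0$ there is $k(\delta')$ such that, for large $N$,
\[F(k+1)-F(k)\leq\delta'\log N\quad\text{for all }k\geq k(\delta').\]

Let $k_1=k(\delta/2)$ and $k_2=k(\delta/(2k_1))$. Let $z$ be the product of the first $k_1$ of the $\Gamma_l$, and $u$ the product of the next $k_2$. Conditionally on any values of $T_1,\ldots,T_{k_1+k_2}$, the two quantities in the statement are non-negative. Their averages are $F(k_1+1)-F(k_1)$ and $F(k_1+k_2)-F(k_2)$, each at most $\frac\delta2\log N$. Condition on values for which their sum is at most $\delta\log N$, and take $k_0=2\max(k_1,k_2)$.
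\end{proof}

\section{An extremal configuration of points and lines}\label{sec-ext}

Fix $0<\epsilon\leq1$. In this section and the next, $A,B\subset K^\times$ and $W_1,W_2\subset K$ are sets of size at most $N$ such that
\begin{equation}\label{eq-small}
\max\left(\frac{\abs{A^{[m]}B^{[n]}}}{\abs A\abs B},\ \frac{\abs{A+W_1}}{\abs A\abs{W_1}},\ \frac{\abs{B+W_2}}{\abs B\abs{W_2}}\right)\leq N^{-\epsilon}.
\end{equation}
We assume that $N$ is large in terms of $\epsilon$, and write $L=\log N$. Implied constants, and the rate of decay in $o(1)$, depend only on $\epsilon$ unless we say otherwise. In particular they do not depend on $m$ or $n$.

Apply Proposition~\ref{prop-mult} with $\delta=\epsilon^2/400$, and put $\eta=\delta/(k_0+4)$. Let $\Omega$ be the set of tuples $\omega=(X,Y,w_1,w_2,z)$, where the first four coordinates range over $A\times B\times W_1\times W_2$ and the last over the support of the multiplier. To $\omega$ we attach its \emph{point} and its \emph{line},
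\[P=(T,\Gamma z,w_1,w_2)\quad\text{and}\quad\ell=(z,X+w_1,Y+w_2).\]
A \emph{point event} is a subset of $\Omega$ determined by $P$, and a \emph{line event} is one determined by $\ell$. The names are explained by \eqref{eq-coords}, which gives
\begin{equation}\label{eq-incidence}
X+w_1=z^{-n}\cdot T^i(\Gamma z)^n+w_1\quad\text{and}\quad Y+w_2=z^m\cdot T^j(\Gamma z)^{-m}+w_2.
\end{equation}

\subsection{The maximising distribution}
The first property below is a hypercontractive inequality. We obtain it through the description of such inequalities by relative entropy, which goes back to Ahlswede and G\'acs \cite{AhGa76}.

\begin{proposition}\label{prop-ext}
There is a probability distribution $\nu$ on $\Omega$ with the following properties.
\begin{enumerate}
\item For every point event $E$ and line event $F$,
\[\nu(E\cap F)^{2-\eta}\leq\nu(E)\nu(F).\]
\item Uniformly over functions $g$ and constants $c$, each of $\nu(X=g(\ell))$, $\nu(Y=g(\ell))$, and $\nu(z=c)$ is $o(1)$.
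\item If $z$ is distributed according to $\nu$, then there is an independent random variable $u$ in $K^\times$ such that, for all functions $f$ and $g$,
\[H(f(z),g(u)\mid zu)\geq\eta\big(H(f(z))+H(g(u))\big).\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\pi_0$ be the law of the variable $u$ in Proposition~\ref{prop-mult}. For a distribution $\nu$ on $\Omega$ and a distribution $\pi$ on the support of $\pi_0$, take $\omega\sim\nu$ and $u\sim\pi$ independently and define
\[\Phi(\nu,\pi)=H(\omega\mid P)+H(\omega\mid\ell)-\eta H(\omega)-2I(z;zu)-2\eta H(u).\]

\emph{A regular starting point.} Let $\nu_0$ be the product distribution in which the first four coordinates are uniform and $z$ is as in Proposition~\ref{prop-mult}. Put $a_0=\log(1/\nu_0(\omega\mid P))$. Let $e^{a_1}$ be the number of representations of $X+w_1$ in $A+W_1$, and $e^{a_2}$ that of $Y+w_2$ in $B+W_2$, so that $\nu_0(\omega\mid\ell)=e^{-a_1-a_2}$. By \eqref{eq-small},
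\[\bbe a_0=H(\Gamma\mid T,\Gamma z)=H(\Gamma\mid T)+H(z)-H(\Gamma z\mid T)\geq(\epsilon-\delta)L.\]
At most $N^2$ tuples share a point, so the range $a_0>3L$ contributes $o(1)$ to this mean. Hence $\epsilon L/2\leq a_0\leq3L$ with probability at least $\epsilon/8$. By \eqref{eq-small} again, $a_1,a_2\in[\epsilon L/2,L]$ with probability $1-o(1)$. If $\mu_0$ is the law of $zu$ under $(\nu_0,\pi_0)$, then \eqref{eq-var} and Markov's inequality give
\begin{equation}\label{eq-goodz}
\KL\big((\pi_0)_z\,\|\,\mu_0\big)\leq16\delta L/\epsilon
\end{equation}
with probability at least $1-\epsilon/16$. By pigeonholing there are $b_0,b_1,b_2\geq\epsilon L/2$ and a set $\Omega_0$ with $\nu_0(\Omega_0)\gg L^{-3}$ on which \eqref{eq-goodz} holds and $b_l\leq a_l\leq b_l+1$ for $l=0,1,2$.

Within $\Omega_0$, at most $e^{b_0+1}$ tuples share a point. On any one line $X$ takes at most $e^{b_1+1}$ values and $Y$ at most $e^{b_2+1}$, and these two values determine the tuple. Let $\nu_1$ be $\nu_0$ conditioned on $\Omega_0$. Under $\nu_1$, Jensen's inequality gives
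\[H(\omega\mid P)=\bbe\big(a_0+\log\nu_0(\Omega_0\mid P)\big)\geq b_0+\log\nu_0(\Omega_0),\]
and similarly $H(\omega\mid\ell)\geq b_1+b_2+\log\nu_0(\Omega_0)$. Using \eqref{eq-var}, \eqref{eq-goodz}, and the choice of $\eta$, we find that
\begin{equation}\label{eq-start}
\Phi(\nu_1,\pi_0)\geq\sum_lb_l-\Big(3\delta+\frac{32\delta}{\epsilon}\Big)L-O(\log L)\geq\sum_lb_l-\frac{\epsilon L}{10}.
\end{equation}
By compactness we may choose $(\nu,\pi)$ to maximise $\Phi$ subject to $\nu(\Omega_0)=1$. Write $\Phi$ also for the maximum value.

\emph{Property \textup{(1)}.} Let $\mu$ be the law of $zu$ under $(\nu,\pi)$. On the support of $\nu$ define
\[\phi(\omega)=\log\frac1{\nu(\omega\mid P)}+\log\frac1{\nu(\omega\mid\ell)}-\eta\log\frac1{\nu(\omega)}-2\KL(\pi_z\,\|\,\mu)-2\eta H(u).\]
Its mean under $\nu$ is $\Phi$. Let $\nu'$ be any distribution on the support of $\nu$, and use subscripts for the laws of $P$ and $\ell$. The chain rule and \eqref{eq-var} give
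\[\Phi\geq\Phi(\nu',\pi)\geq\bbe_{\nu'}\phi-(2-\eta)\KL(\nu'\,\|\,\nu)+\KL(\nu'_P\,\|\,\nu_P)+\KL(\nu'_\ell\,\|\,\nu_\ell).\]
Relative entropy vanishes to second order at $\nu'=\nu$, so $\phi$ must be identically $\Phi$. Consequently
\[\KL(\nu'_P\,\|\,\nu_P)+\KL(\nu'_\ell\,\|\,\nu_\ell)\leq(2-\eta)\KL(\nu'\,\|\,\nu).\]
When $\nu'$ is $\nu$ conditioned on $E\cap F$, the terms on the left are at least $\log(1/\nu(E))$ and $\log(1/\nu(F))$, while $\KL(\nu'\,\|\,\nu)=\log(1/\nu(E\cap F))$. This proves (1).

\emph{Property \textup{(2)}.} Since $\phi=\Phi$, inequality \eqref{eq-start} implies that
\[\nu(\omega\mid P)\nu(\omega\mid\ell)\leq N^{\epsilon/10}e^{-b_0-b_1-b_2}\]
on the support of $\nu$. Our bounds on the number of tuples with a given point or line show that, outside an event of measure $O(N^{-\epsilon/10})$, the two factors are at least $N^{-\epsilon/10}e^{-b_0}$ and $N^{-\epsilon/10}e^{-b_1-b_2}$ respectively. Outside this event, therefore,
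\[\nu(\omega\mid P)\leq N^{\epsilon/5}e^{-b_0}\quad\text{and}\quad\nu(\omega\mid\ell)\leq N^{\epsilon/5}e^{-b_1-b_2}.\]
The pair $(P,z)$ determines $\omega$, the pair $(\ell,X)$ leaves at most $e^{b_2+1}$ choices, and $(\ell,Y)$ leaves at most $e^{b_1+1}$. As every $b_l$ is at least $\epsilon L/2$, (2) follows.

\emph{Property \textup{(3)}.} Condition $\nu$ on the value of $f=f(z)$ and $\pi$ on the value of $g=g(u)$, and average over these values. Then $H(\omega\mid P)$ falls by at most $H(f)$, $H(\omega\mid\ell)$ is unchanged, $H(\omega)$ does not increase, and $H(u)$ falls by $H(g)$. Since $(z,zu)$ determines $(f,g)$, the quantity $I(z;zu)=H(z)-H(z\mid zu)$ falls by exactly $H(f)-H(f,g\mid zu)$. Maximality gives
\[-H(f)+2H(f)-2H(f,g\mid zu)+2\eta H(g)\leq0,\]
and (3) follows because $\eta\leq1/2$.
\end{proof}

From now on we work on the support of $\nu$. We use property (1) only through the following statement, which says that the point and the line have little information in common.

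\begin{lemma}\label{lem-common}
If $f(P)=g(\ell)$ throughout an event $G$, then there is a value $c$ with $\nu(G\cap\{f=c\})\geq\nu(G)^{2/\eta}$.
\end{lemma}
\begin{proof}
Let $x_c=\nu(G\cap\{f=c\})$. By Proposition~\ref{prop-ext}(1) and the Cauchy--Schwarz inequality,
\[\sum_cx_c^{1-\eta/2}\leq\sum_c\nu(f=c)^{1/2}\nu(g=c)^{1/2}\leq1.\]
Hence $\nu(G)=\sum_cx_c\leq\max_cx_c^{\eta/2}$.
\end{proof}

\subsection{The valuations of the slope}
Property (3) prevents the variation of $\log\abs z_v$ from being carried by rare large values. The reason is that a sum reveals most of the information about a rare event; the same principle appears in \cite[Lemma 2.1]{ZZW26}.

\begin{lemma}\label{lem-tails}
Let $\xi,\zeta$ be independent real random variables such that
\[H(f(\xi),g(\zeta)\mid\xi+\zeta)\geq\eta\big(H(f(\xi))+H(g(\zeta))\big)\]
for all $f,g$. Suppose that $\sigma=\bbe\abs{\xi-\xi'}>0$, where $\xi'$ is an independent copy of $\xi$. Then there are $\theta_0=\theta_0(\eta)>0$ and $b\in\bbr$ with
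\[\bbp(\xi\leq b)\geq\theta_0\quad\text{and}\quad\bbp(\xi\geq b+\theta_0\sigma)\geq\theta_0.\]
\end{lemma}
\begin{proof}
Translate so that $0$ is a median of both variables. For $x\geq0$ put $p(x)=\bbp(\abs\xi>x)+\bbp(\abs\zeta>x)$, and let $\tau=e^{-40/\eta}$.

Suppose that $p(x)\leq\tau$. Let $f$ and $g$ be the indicators of $\abs\xi>4x$ and $\abs\zeta>4x$. Let $E=\{\abs{\xi+\zeta}>2x\}$ and $F=\{(f,g)\neq(0,0)\}\backslash E$. Then $\bbp(E)\leq p(x)$, and $\bbp(F)\leq p(x)^2$ because both $\abs\xi$ and $\abs\zeta$ exceed $x$ on $F$. Since $H(1_F)\leq2\bbp(F)^{1/2}$,
\[H(f,g\mid\xi+\zeta)\leq H(1_F)+\bbp(E\cup F)\log4\leq5p(x).\]
On the other hand $H(f)+H(g)\geq p(4x)\log(1/\tau)$. The hypothesis thus gives $p(4x)\leq p(x)/8$.

Let $x_0$ be the least $x\geq0$ with $p(x)\leq\tau$. If $x_0=0$ then $p(0)=0$, contrary to $\sigma>0$. Integrating the bounds $p(4^kx_0)\leq8^{-k}\tau$ gives $\bbe\abs\xi\leq3x_0$, and so $\sigma\leq6x_0$. We claim that
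\begin{equation}\label{eq-spread}
\bbe\min(1,\abs\xi/x_0)\gg_\eta1.
\end{equation}
By the minimality of $x_0$ we have $\bbp(\abs\xi\geq x_0)+\bbp(\abs\zeta\geq x_0)\geq\tau$. The claim is clear if the first term is at least $\tau/2$. Otherwise, changing both signs if necessary, $\bbp(\zeta\geq x_0)\geq\tau/4$. For $0<y<x_0$ the event $\zeta>y$ then has probability in $[\tau/4,1/2]$. The hypothesis gives $H(1_{\zeta>y}\mid\xi+\zeta)\gg_\eta1$, so by Fano's inequality
\[\bbp(1_{\zeta>y}\neq1_{\xi+\zeta>y})\gg_\eta1.\]
Averaging over $y$ proves \eqref{eq-spread}. It follows that $\bbp(\abs\xi\geq cx_0)\geq c$ for some $c=c(\eta)>0$, which suffices because $0$ is a median of $\xi$.
\end{proof}

For a place $v$ define
\[\sigma_v=\bbe\big\lvert\log\abs{z/z'}_v\big\rvert,\]
where $z,z'$ are independent and distributed according to $\nu$. We next show that a gap comparable to $\sigma_v$ is already present among the lines through many single points.

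\begin{lemma}\label{lem-gap}
There is $\theta=\theta(\eta)>0$ such that, for every place $v$ with $\sigma_v>0$, there are $b_v\in\bbr$ and a point event $E_v$ with $\nu(E_v)\geq\theta$ on which
\[\nu(\log\abs z_v\leq b_v\mid P)\geq\theta\quad\text{and}\quad\nu(\log\abs z_v\geq b_v+\theta\sigma_v\mid P)\geq\theta.\]
\end{lemma}
\begin{proof}
By Proposition~\ref{prop-ext}(3), Lemma~\ref{lem-tails} applies to $\xi=\log\abs z_v$ and $\zeta=\log\abs u_v$. It provides an open interval $I$ of length $\theta_0\sigma_v$ such that $\theta_0\leq\nu(\xi>y)\leq1-\theta_0$ for all $y\in I$.

For such $y$, let $g(\ell)=1_{\xi>y}$ and let $f(P)$ be the more likely value of $g$ given $P$. Lemma~\ref{lem-common} gives $\nu(f=g)\leq(1-\theta_0)^{\eta/2}$. Hence, if $\xi,\xi'$ are sampled independently given $P$, then $\xi\leq y<\xi'$ with probability $\gg1$. Averaging over $y$, with probability $\gg1$ the interval $[\xi,\xi']$ covers a proportion $\gg1$ of $I$. Cut $I$ into a sufficiently large bounded number of equal pieces. Some fixed piece, with endpoints $b<b'$, lies in $[\xi,\xi']$ with probability $\gg1$. That is,
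\[\bbe\big(\nu(\xi\leq b\mid P)\,\nu(\xi\geq b'\mid P)\big)\gg1,\]
with $b'-b\gg\sigma_v$, and the lemma follows.
\end{proof}

\section{Concentration of slopes at one place}\label{sec-local}

Fix a place $v$ and write $\abs\cdot$ for $\abs\cdot_v$. We first record an approximate form of Lemma~\ref{lem-common}.
\begin{itemize}
\item[$(\ast)$] If $r>0$ and $\abs{f(P)-g(\ell)}\leq r$ on an event $G$ with $\nu(G)\gg1$, then there is a set $Q\subset K_v$ of diameter at most $r$ with $\nu(G\cap\{f\in Q\})\gg1$.
\end{itemize}
At a finite place, apply Lemma~\ref{lem-common} to the closed balls of radius $r$ containing $f$ and $g$. At a real place, first fix the value of $\lfloor f/r\rfloor-\lfloor g/r\rfloor\in\{-1,0,1\}$.

The next lemma is the heart of the proof. What matters is that the measure of $G'$ does not depend on $\Lambda$.

\begin{lemma}\label{lem-local}
Let $\theta,M>0$ and $\Lambda>1$, with $\Lambda\geq4$ if $v$ is real, and let $J\geq1$ be an integer. Let $t,w$ be $K$-valued functions of $P$, and $\alpha,s$ be $K$-valued functions of $\ell$, such that
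\[s=\alpha t+w.\]
Suppose that $\nu(t=g(\ell))\leq\theta/6$ for every function $g$. Let $E_0$ be a point event on which
\[\nu(\abs\alpha\leq M\mid P)\geq\theta\quad\text{and}\quad\nu(\abs\alpha\geq\Lambda M\mid P)\geq\theta.\]
Then every event $G\subseteq E_0\cap\{\abs\alpha\geq\Lambda M\}$ with $\nu(G)\geq\theta$ contains an event $G'$ with $\nu(G')\gg_{\theta,\eta,J}1$ such that
\[\abs{\alpha(\omega)/\alpha(\omega')-1}\leq\Lambda^{-J}\quad\text{for all }\omega,\omega'\in G'.\]
\end{lemma}
\begin{proof}
Implied constants in this proof depend on $\theta$, $\eta$, and $J$.

\emph{Choosing a scale.} For each line $\ell$ occurring in $G$, let $\rho(\ell)\geq0$ be the least radius of a closed ball in $K_v$ that contains $t$ with probability at least $1/2$, conditionally on $G$ and $\ell$. Let $c(\ell)$ be a centre of such a ball. By the hypothesis on $t$, the event
\[G_1=G\cap\{\abs{t-c(\ell)}\leq\rho(\ell)\}\cap\{\rho(\ell)>0\}\]
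has measure at least $\theta/2-\theta/6=\theta/3$.

Define $\kappa$ by $\kappa^{\eta/2}=\theta^2/18$. Choose $O(1/\kappa)$ positive thresholds so that each open interval $I$ into which they cut $(0,\infty)$ has $\nu(G_1\cap\{\rho\in I\})\leq\kappa$. Sample $\omega,\omega'$ independently given $P$. Both lie in $G_1$ with probability at least $\theta^2/9$. Writing $p_I=\nu(G_1\cap\{\rho\in I\}\mid P)$, the probability that both lie in $G_1$ and have their radii in the same interval is
\[\bbe\sum_Ip_I^2\leq\bbe\max_Ip_I\leq\kappa^{\eta/2}.\]
The last inequality is Lemma~\ref{lem-common}, with $f(P)$ the maximising interval and $g(\ell)$ the interval containing $\rho(\ell)$. Hence there is a threshold $r>0$ such that, with probability $\gg1$, we have $\omega,\omega'\in G_1$ and $\rho(\omega)\leq r\leq\rho(\omega')$. Put
\[G^-=G_1\cap\{\rho\leq r\}\quad\text{and}\quad G^+=G_1\cap\{\rho\geq r\}.\]
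We obtain a point event $E\subseteq E_0$ with $\nu(E)\gg1$ on which $\nu(G^-\mid P)\gg1$ and $\nu(G^+\mid P)\gg1$.

\emph{Shrinking the box.} On $E\cap G^-$ we have $\abs{t-c(\ell)}\leq r$. By $(\ast)$ there is a point event $E_1\subseteq E$ with $\nu(E_1)\gg1$ on which the values of $t$ have diameter at most $r$. Let $t_1$ be one of them. The event $E_1\cap\{\abs\alpha\leq M\}$ has measure at least $\theta\nu(E_1)$, and on it
\[\abs{w-(s-\alpha t_1)}\leq Mr.\]
By $(\ast)$ there is a point event $E_1'\subseteq E_1$ with $\nu(E_1')\gg1$ on which the values of $w$ have diameter at most $Mr$. Let $\widetilde w$ be one of them. On $E_1'\cap\{\abs\alpha\geq\Lambda M\}$, which has measure at least $\theta\nu(E_1')$,
\[\abs{t-(s-\widetilde w)/\alpha}\leq r/\Lambda.\]
Another use of $(\ast)$ gives a point event $E_2\subseteq E_1'$ with $\nu(E_2)\gg1$ on which the values of $t$ have diameter at most $r/\Lambda$. After $J$ such rounds we have a point event $E_*\subseteq E$ with $\nu(E_*)\gg1$, and constants $t_*,w_*$, such that on $E_*$
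\[\abs{t-t_*}\leq r\Lambda^{-J}\quad\text{and}\quad\abs{w-w_*}\leq Mr\Lambda^{1-J}.\]

\emph{Reading off the slope.} Let $F$ be the event that $\ell$ is the line of some tuple in $E_*\cap G^+$. Then $\nu(G\cap F)\geq\nu(E_*\cap G^+)\gg1$. Every such line has $\abs\alpha\geq\Lambda M$ and passes through the box just found. Thus
\[\abs{s-\alpha t_*-w_*}\leq C_v\abs\alpha r\Lambda^{-J}\quad\text{on }F,\]
where $C_v=1$ if $v$ is finite and $C_v=2$ if $v$ is real. Every such line also has $\rho(\ell)\geq r$, so the event
\[G_2=G\cap F\cap\{\abs{t-t_*}\geq r\}\]
has measure at least $\nu(G\cap F)/2$. Define $f(P)=-(w-w_*)/(t-t_*)$ when $t\neq t_*$. On $G_2$,
\[\abs{f/\alpha-1}=\frac{\abs{s-\alpha t_*-w_*}}{\abs\alpha\abs{t-t_*}}\leq C_v\Lambda^{-J}.\]

If $v$ is finite, this says that $f(P)$ and $\alpha(\ell)$ lie in the same coset of the multiplicative group $\{x:\abs{x-1}\leq\Lambda^{-J}\}$, and Lemma~\ref{lem-common} finishes the proof. If $v$ is real, then $f$ and $\alpha$ have the same sign, and $\log\abs f$ and $\log\abs\alpha$ differ by at most $4\Lambda^{-J}$. Divide $\bbr$ into intervals of length $\Lambda^{-J}/2$. Fix the common sign and the bounded offset between the intervals containing $\log\abs f$ and $\log\abs\alpha$, and then apply Lemma~\ref{lem-common}.
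\end{proof}

\section{Lower bounds on the sumset}\label{sec-sum}

We now combine the information from all places.

\begin{theorem}\label{th-precise}
For every $0<\epsilon\leq1$ there are $d_0$ and $N_0$ such that the following holds. Let $m,n$ be coprime non-zero integers with $\max(\abs m,\abs n)\geq d_0$, and let $N\geq N_0$. If $A,B\subset\qtr\backslash\{0\}$ and $W_1,W_2\subset\qtr$ are non-empty sets of size at most $N$, then
\[\max\left(\frac{\abs{A^{[m]}B^{[n]}}}{\abs A\abs B},\ \frac{\abs{A+W_1}}{\abs A\abs{W_1}},\ \frac{\abs{B+W_2}}{\abs B\abs{W_2}}\right)>N^{-\epsilon}.\]
\end{theorem}
\begin{proof}
Suppose not, so that \eqref{eq-small} holds in the field $K$ generated by the four sets. Take $\nu$ from Proposition~\ref{prop-ext} and $\theta$ from Lemma~\ref{lem-gap}. Put $d=\max(\abs m,\abs n)$ and $d'=\min(\abs m,\abs n)$.

For each $e\in\{d,d'\}$, one of the identities \eqref{eq-incidence} takes the form
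\[s=z^et+w,\]
with $s$ a function of $\ell$ and $t,w$ functions of $P$. (If the power of $z$ in the identity is negative, multiply through by $z^e$, so that $t$ is $w_1$ or $w_2$.) Given $\ell$, the value of $t$ determines $X$ in the first identity and $Y$ in the second. By Proposition~\ref{prop-ext}(2) we have $\nu(t=g(\ell))=o(1)$ for every $g$, so Lemma~\ref{lem-local} is available for both $\alpha=z^d$ and $\alpha=z^{d'}$.

Let $q$ be the largest prime power dividing $d$, and let $p$ be its prime. Note that $q\to\infty$ as $d\to\infty$. Take $\omega,\omega'$ independently from $\nu$, with last coordinates $z,z'$, and put
\[\gamma=z/z',\qquad\beta=\gamma^{d/q},\qquad\bar h=\bbe h(\gamma)=\frac12\sum_vn_v\sigma_v.\]
By Proposition~\ref{prop-ext}(2) we have $\gamma\neq\pm1$, and hence $\beta\neq1$, with probability $1-o(1)$. Thus $\bar h\geq1/5$ by \eqref{eq-schinzel}.

Discard the places with $\sigma_v=0$. Discard also those with $\sigma_v<1/10$ that are real or lie above $p$. The discarded places contribute at most $1/5$ to $\sum_vn_v\sigma_v$, so the set $V$ of remaining places satisfies
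\begin{equation}\label{eq-remaining}
\sum_{v\in V}n_v\sigma_v\geq\bar h.
\end{equation}
Let $q_v=q$ if $v\mid p$, and $q_v=1$ otherwise. We claim that, for every $v\in V$, with probability $\gg1$,
\begin{equation}\label{eq-close}
\abs{\beta-1}_v\leq q_ve^{-d\theta\sigma_v}.
\end{equation}

Let $J=\lceil10/\theta\rceil$. Apply Lemma~\ref{lem-local}, with $\theta^2$ in place of $\theta$, to $\alpha=z^d$ and
\[M=e^{db_v},\quad\Lambda=e^{d\theta\sigma_v},\quad E_0=E_v,\quad G=E_v\cap\{\log\abs z_v\geq b_v+\theta\sigma_v\}.\]
If $v$ is real then $\Lambda\geq e^{d\theta/10}\geq4$ for large $d$, as required. We obtain $G'\subseteq G$ with $\nu(G')\gg1$ such that
\begin{equation}\label{eq-dth}
\abs{\beta^q-1}_v=\abs{\gamma^d-1}_v\leq e^{-Jd\theta\sigma_v}\quad\text{whenever }\omega,\omega'\in G'.
\end{equation}

If $v$ is real, pass to a part of $G'$, of at least half its measure, on which $z$ has constant sign. Then $\beta>0$, so $\abs{\beta-1}_v\leq\abs{\beta^q-1}_v$ and \eqref{eq-close} holds.

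If $v$ is finite, apply Lemma~\ref{lem-local} again, with a smaller constant in place of $\theta$, to the event $G'$ and
\[\alpha=z^{d'},\qquad M=e^{d'b_v},\qquad\Lambda=e^{d'\theta\sigma_v}.\]
This gives $G''\subseteq G'$ with $\nu(G'')\gg1$ such that, for $\omega,\omega'\in G''$, both $\gamma^d$ and $\gamma^{d'}$ belong to the group
\[\{x\in K^\times:\abs{x-1}_v\leq e^{-J\theta\sigma_v}\}.\]
As $d$ and $d'$ are coprime, so does $\gamma$, and hence so does $\beta$. If $v\nmid p$, then $\abs{\beta-1}_v<1$ implies $\abs{\beta^q-1}_v=\abs{\beta-1}_v$. If $v\mid p$, then $J\theta\sigma_v\geq1$, so $\abs{\beta-1}_v\leq1/e<p^{-1/(p-1)}$. The binomial theorem then gives $\abs{\beta^q-1}_v=\abs{\beta-1}_v/q$. In both cases \eqref{eq-close} follows from \eqref{eq-dth}, and the claim is proved.

Consequently there is $c=c(\epsilon)\in(0,1]$ such that, for each $v\in V$, with probability at least $c$ we have both \eqref{eq-close} and $\beta\neq1$. Apply \eqref{eq-liouville} to $\beta$ on the event $\beta\neq1$, take expectations, and use \eqref{eq-remaining}. This gives
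\[c\,(d\theta\bar h-\log q)\leq\bbe h(\beta)+\log2=\frac dq\bar h+\log2.\]
Dividing by $d\bar h\geq q/5$, we obtain
\[c\theta\leq\frac{1+5\log(2q)}{q}.\]
The left-hand side depends only on $\epsilon$, so this is false once $d$ is large.
\end{proof}

Theorem~\ref{th-main} is the case $W_1=B$ and $W_2=A$, with $N<N_0$ absorbed by the implied constant.

\section{Powers and many-fold sums}\label{sec-pow}

In both proofs we may assume that $\epsilon\leq1$ and that $\abs A$ is large.

\begin{proof}[Proof of Theorem~\ref{th-main2}]
Let $N=\abs A$, and take $d_0$ from Theorem~\ref{th-precise} with $\epsilon/2$ in place of $\epsilon$. Call $j\geq1$ exceptional if both the sumset and the product set of $A^{[j]}$ have at most $N^{2-\epsilon}$ elements. Suppose that $i<j$ are exceptional, and write $j/i=m/n$ in lowest terms. Then
\[(A^{[i]})^{[m]}(A^{[j]})^{[n]}=(A^{[i]}A^{[i]})^{[m]}\]
has at most $N^{2-\epsilon}$ elements. Apply Theorem~\ref{th-precise} to the pair $A^{[i]},A^{[j]}$, with $W_1=A^{[i]}$ and $W_2=A^{[j]}$. All three ratios are at most $4N^{-\epsilon}\leq N^{-\epsilon/2}$, so $m,n<d_0$. Taking $i$ to be the least exceptional integer shows that there are at most $d_0^2$ of them.

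For the second assertion, apply Theorem~\ref{th-precise} to the pair $A,A^{[d]}$, with $(m,n)=(d,1)$, $W_1=A^{[d]}$, and $W_2=A$. The weighted product set is $(AA)^{[d]}$, and both sumsets equal $A+A^{[d]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main3}]
Suppose that $\abs{A^{[m]}A^{[n]}}\leq\abs A^{2-\epsilon}$ and $\abs{kA}\leq\abs A^{k-\epsilon}$. For some $1\leq l<k$, the set $W=lA$ satisfies $\abs{A+W}\leq\abs A^{1-\epsilon/k}\abs W$. This contradicts Theorem~\ref{th-precise} with $B=A$, $W_1=W_2=W$, $N=\abs A^k$, and $\epsilon/k^2$ in place of $\epsilon$.
\end{proof}

\section{On the loss in the exponent}\label{sec-sharp}

We finish by checking that the construction of \cite{BSSZ26} adapts to weighted products.

\begin{proposition}\label{prop-sharp}
There is an absolute constant $c>0$ such that, for all non-zero integers $m,n$, there are $A,B\subset\qtr\backslash\{0\}$ of arbitrarily large common size $N$ with
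\[\max\big(\abs{A+B},\abs{A^{[m]}B^{[n]}}\big)\leq N^{2-c/d},\qquad d=\max(\abs m,\abs n).\]
\end{proposition}
\begin{proof}
Here $C$ denotes various absolute constants. There are totally real fields $K$ of arbitrarily large degree $r$ with discriminant at most $C^r$ \cite{Ma78}. Their regulators are also at most $C^r$, by the class number formula and the bound of \cite{Lo00} for the residue of the zeta function.

Let $G$ be the set of squares of those units all of whose conjugates have absolute value in $[e^{-R},e^R]$. Averaging over translates of a cube in the logarithmic embedding, and taking differences, gives $\abs G\geq(R/C)^{r-1}$. Fix an absolute $R$ so that $\abs G\geq10^r$. Covering $[-2R,2R]^r$ by cubes of side $R$ shows that $\abs{GG}\leq4^r\abs G$.

For a large even integer $M$, let $Q$ be the set of algebraic integers of $K$ with all conjugates in $(M,2M)$. The same averaging argument, followed by a translation by $3M/2$, gives $\abs Q\geq(M/C)^r$. If a unit $x$ is a ratio of two elements of $Q$, then every conjugate of $x-1$ has absolute value less than $1$, so $x=1$. Hence $A=G^{[n]}Q$ and $B=G^{[m]}Q$ both have size $N=\abs G\abs Q$, and
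\[\abs{A^{[m]}B^{[n]}}\leq\abs{GG}\abs Q^2\leq(2/5)^rN^2.\]
Distinct algebraic integers differ by at least $1$ in some embedding, so
\[N\leq\abs{A+B}\leq(5Me^{2dR})^r.\]
We can therefore choose $M$ with $\log M\ll d$ so that $\abs{A+B}\leq\abs Q^{3/2}\leq N^{3/2}$. Then $\log N\ll dr$, and the result follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABP25} R. Agrawal, T. F. Bloom, and G. Petridis, \emph{More on the sum-product problem for integers with few prime factors}, arXiv:2512.04931.
\bibitem{AhGa76} R. Ahlswede and P. G\'acs, \emph{Spreading of sets in product spaces and hypercontraction of the Markov operator}, Ann. Probab. 4 (1976), 925--939.
\bibitem{BSSZ26} T. F. Bloom, W. Sawin, C. Schildkraut, and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.
\bibitem{BoCh04} J. Bourgain and M.-C. Chang, \emph{On the size of $k$-fold sum and product sets of integers}, J. Amer. Math. Soc. 17 (2004), 473--497.
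\bibitem{Ch03} M.-C. Chang, \emph{The Erd\H{o}s--Szemer\'edi problem on sum set and product set}, Ann. of Math. 157 (2003), 939--957.
\bibitem{CoZa25} A. Cohen and D. Zakharov, \emph{Moderate-doubling sets in $\mathbb{F}_2^n$ intersect subspaces}, arXiv:2512.19884.
\bibitem{El97} G. Elekes, \emph{On the number of sums and products}, Acta Arith. 81 (1997), 365--367.
\bibitem{ENR00} G. Elekes, M. B. Nathanson, and I. Z. Ruzsa, \emph{Convexity and sumsets}, J. Number Theory 83 (2000), 194--201.
\bibitem{Er77} P. Erd\H{o}s, \emph{Problems and results on combinatorial number theory III}, Number Theory Day, Lecture Notes in Math. 626, Springer, 1977, 43--72.
\bibitem{ErSz83} P. Erd\H{o}s and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.
\bibitem{Ga71} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971), 77--81.
\bibitem{HRSZ25} B. Hanson, M. Rudnev, I. Shkredov, and D. Zhelezov, \emph{The sum-product problem for integers with few prime factors}, Compos. Math. 161 (2025), 427--446.
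\bibitem{JiSh26} X. Jia and J. Shen, \emph{Bounds for the real sum-product exponent}, arXiv:2612.49722.
\bibitem{KaVe83} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.
\bibitem{Lo00} S. Louboutin, \emph{Explicit bounds for residues of Dedekind zeta functions, values of $L$-functions at $s=1$, and relative class numbers}, J. Number Theory 85 (2000), 263--282.
\bibitem{Ma78} J. Martinet, \emph{Tours de corps de classes et estimations de discriminants}, Invent. Math. 44 (1978), 65--73.
\bibitem{PaZh21} D. P\'alv\"olgyi and D. Zhelezov, \emph{Query complexity and the polynomial Freiman--Ruzsa conjecture}, Adv. Math. 392 (2021), 108043.
\bibitem{Sc73} A. Schinzel, \emph{On the product of the conjugates outside the unit circle of an algebraic number}, Acta Arith. 24 (1973), 385--399; Addendum, ibid. 26 (1975), 329--331.
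\bibitem{So09} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009), 402--408.
\bibitem{ZZW26} K. Zhang, Y. Zeng, and Y. Wang, \emph{Near-quadratic sum-product estimates in fixed number fields}, arXiv:2610.36930.
\end{thebibliography}
\end{document}
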